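\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\poly}{\mathrm{poly}}
\newcommand{\eps}{\varepsilon}
\newcommand{\yes}{\smallskip\noindent\textnormal{YES Case:} }
\newcommand{\no}{\smallskip\noindent\textnormal{NO Case:} }

\title{On the Near-Linear Inapproximability of Even Set\\ and of Learning Parities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Suppose that a binary linear code of length $N$ either has a nonzero codeword of weight at most $k$, or has minimum distance at least $(1/2-\eps)N$. For $k=O(\log N)$ a simple randomized algorithm tells these cases apart in polynomial time. We show that no polynomial time algorithm does so for some $k=2^{O((\log\log N)^4)}$, unless $3$-SAT can be solved in time $2^{n^\delta}$ for every $\delta>0$. Under the same assumption, minimum distance (\textsc{EvenSet}) and maximum likelihood decoding (\textsc{VectorSum}) cannot be approximated within $N/2^{O((\log\log N)^4)}$. This nearly matches the known $O(N/\log N)$-approximation. The best previous hardness factor was $N^{1-\eps}$.

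Our reduction also nearly determines how much adversarial noise can be tolerated in properly learning a parity of $N$ variables. Noise rate $O(\log N)/N$ is tractable. We show that at rate $2^{O((\log\log N)^4)}/N$ it is hard to achieve accuracy $51\%$, even with a polynomial of any constant degree. Finally, we show that the Euclidean shortest and closest vector problems are hard to approximate within $\sqrt N/2^{O((\log\log N)^4)}$, just short of the factor $\sqrt{N/\log N}$ at which they lie in $\mathsf{coAM}$.

The reduction is deterministic and does not use the PCP theorem. It rests on a local-to-global theorem for sparse functions on $\F_2^n$, which we prove by a recursion on linear lossless condensers.
\end{abstract}

\section{Introduction}

If a system of linear equations has a very sparse solution, can we efficiently find a solution that is sparse in any nontrivial sense? In coding theory, this asks whether a code with a very light codeword can be told apart from a code of linear distance. In learning theory, it asks whether a parity of few variables can be learned by a hypothesis that ignores most variables. In dual form, it asks how many corrupted labels a learner of parities can withstand.

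The two underlying problems are the following. A vector is \emph{$k$-sparse} if its Hamming weight is at most $k$. Logarithms are to base $2$.

\begin{definition}
$k$-\textsc{EvenSet}: given ${\bf M}\in\F_2^{m\times N}$, decide whether ${\bf Mx}={\bf 0}$ has a nonzero $k$-sparse solution.
\end{definition}

\begin{definition}
$k$-\textsc{VectorSum}: given ${\bf M}\in\F_2^{m\times N}$ and ${\bf t}\in\F_2^m$, decide whether ${\bf Mx}={\bf t}$ has a $k$-sparse solution.
\end{definition}

The corresponding minimization problems are the minimum distance problem and the maximum likelihood decoding (or nearest codeword) problem. Both make sense over any field.

Little is known algorithmically. One can guess a set of coordinates containing the support of the solution and then apply Gaussian elimination \cite{Pra62}. A random set of $\alpha N$ coordinates succeeds with probability about $\alpha^k$. Hence weight $O(\log N)$ can be distinguished from weight $\Omega(N)$ in randomized polynomial time. The best known polynomial time approximation factor is $O(N/\log N)$ \cite{BK02,APY09}.

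Bhattacharyya, Gadekar, Ghoshal and Saket \cite{BGGS16} studied the hardness of these problems for small $k$. Under an assumption on $k$-\textsc{Clique}, they ruled out polynomial time algorithms for exact $k$-\textsc{EvenSet} with $k=\omega(\log^2N)$. They also proved hardness of learning $k$-parities by $k$-juntas and, assuming the Exponential Time Hypothesis, a gap of $1+\Omega(1)$ in the sparsity for $k$-\textsc{VectorSum}. Approximating either problem within any constant factor was later shown to be W[1]-hard, first by randomized reductions \cite{BBE21,BCGR23} and recently by deterministic ones \cite{GR26,HLLO26}.

When $k$ is unrestricted, minimum distance is NP-hard \cite{Var97}. Both problems are hard to approximate within any constant, and within $2^{(\log N)^{1-\eps}}$ under quasi-polynomial time reductions \cite{ABSS97,DMS03,CW12,AK14}. Polynomial factors were reached only in 2026. The strongest result is that of Hair and Sahai \cite{HS26}. For each fixed $\eps>0$, they prove NP-hardness of approximating minimum distance within $N^{1-\eps}$ and the Euclidean shortest vector within $N^{1/2-\eps}$. Their paper also describes the preceding work of OpenAI and of Song on the closest vector problem.

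These results leave a wide range open. Weight $\log N$ can be distinguished from linear weight, and weight $N^\eps$ cannot. In this work we show that the threshold lies almost at the bottom of this range.

Hair and Sahai observe that a polynomial time reduction with gap $N^{1-o(1)}$ would refute the following hypothesis. We take it as our assumption and use reductions that run in superpolynomial time.

\begin{hypothesis}\label{hyp}
For some $\delta>0$, no deterministic algorithm solves $3$-\textnormal{SAT} on $n$ variables in time $O(2^{n^\delta})$. Equivalently, $\mathsf{NP}\not\subseteq\bigcap_{\delta>0}\mathsf{DTIME}(2^{n^\delta})$.
\end{hypothesis}

This is much weaker than the Exponential Time Hypothesis, a refutation of which was recently announced \cite{Ope26}. We do not use the latter.

\subsection{Our Results}

All of our results follow from one reduction.

\begin{theorem}[Main reduction]\label{thm:main}
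There are a constant $C$ and a deterministic algorithm with the following property. The input is a $3$-\textnormal{CNF} formula on $n\ge C$ variables and an integer $N$ with $k\le N\le 2^n$, where $k=2^{C\lceil\log n\rceil^4}$. In time $\poly(N)$ the algorithm outputs a matrix ${\bf M}$ with $N$ columns and entries in $\{-1,0,1\}$, and a set $I\subseteq[N]$, such that:

\yes If the formula is satisfiable, some $k$-sparse ${\bf x}\in\{0,1\}^N$ satisfies ${\bf Mx}={\bf 0}$ and $\sum_{i\in I}x_i=1$ over $\Z$.

\no If the formula is unsatisfiable, then for every abelian group $R$, every nonzero ${\bf x}\in R^N$ with ${\bf Mx}={\bf 0}$ has weight greater than $N/k$.
\end{theorem}

The point is that $k$ depends only on $n$, while the weight in the NO case grows linearly with $N$. To state the consequences, write
\[
k_c(N)=2^{c(\log\log N)^4}.
\]
We call a problem \emph{hard} if it has no deterministic polynomial time algorithm under Hypothesis~\ref{hyp}. Randomized algorithms are excluded under the randomized form of the hypothesis.

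\subsubsection*{Gap in the sparsity}

\begin{theorem}\label{thm:even}
For every $\eps>0$ there is a constant $c$ for which the following is hard. Given a binary linear code of length $N$, decide whether:

\yes Some nonzero codeword has weight at most $k_c(N)$.

\no Every nonzero codeword has weight between $(1/2-\eps)N$ and $(1/2+\eps)N$.
\end{theorem}

\begin{corollary}\label{cor:approx}
There is a constant $c$ such that, over every finite field, minimum distance and maximum likelihood decoding are hard to approximate within $N/k_c(N)$.
\end{corollary}

\subsubsection*{Hardness of learning parities}

Suppose that an adversary corrupts an $\eta$ fraction of the labels of a parity on $N$ variables. If $\eta=O(\log N)/N$, then $O(N)$ random examples are all correct with probability $N^{-O(1)}$. Repeated Gaussian elimination therefore finds a parity of accuracy $99\%$ in polynomial time. For constant $\eta$, H\aa stad \cite{Has01} showed that accuracy $51\%$ is NP-hard. Khot extended this to hypotheses that are polynomials of constant degree; his proof appears in \cite{BGGS16}. We show that the hardness persists almost down to the tractable noise rate.

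\begin{theorem}\label{thm:noisy}
For every $\eps>0$ and integer $D\ge1$ there is a constant $c$ for which the following is hard. Given a list of point-value pairs in $\F_2^N\times\F_2$, decide whether:

\yes Some parity satisfies all but a $k_c(N)/N$ fraction of the pairs.

\no Every polynomial of degree at most $D$ satisfies at most a $1/2+\eps$ fraction of the pairs.
\end{theorem}

Without noise, we show that a sparse parity cannot be learned by a junta of nearly linear size.

\begin{theorem}\label{thm:junta}
There is a constant $c$ for which the following is hard. Given a basis of a subspace of $\F_2^N\times\F_2$, let $({\bf z},y)$ be uniform in the subspace, and decide whether:

\yes $y$ always equals a fixed parity of at most $k_c(N)$ coordinates of ${\bf z}$.

\no Every function of at most $N/k_c(N)$ coordinates of ${\bf z}$ equals $y$ with probability exactly $1/2$.
\end{theorem}

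\subsubsection*{Lattice problems}

\begin{corollary}\label{cor:lattice}
There is a constant $c$ such that, for every $1\le p<\infty$, the shortest and closest vector problems for lattices in $\Z^N$ are hard to approximate within $(N/k_c(N))^{1/p}$ in the $\ell_p$ norm.
\end{corollary}

For $p=2$, both problems lie in $\mathsf{coAM}$ at the factor $\sqrt{N/\log N}$ \cite{GG00}.

\medskip\noindent
\emph{Remark.} Under the weaker assumption that $\mathsf{NP}$ is not contained in quasi-polynomial time, all five statements hold with $2^{(\log N)^\gamma}$ in place of $k_c(N)$, for every fixed $\gamma>0$. Our results stop short in two respects. We do not reach $k=\poly(\log N)$. Also, the reduction is neither polynomial time nor FPT, so it does not replace the NP-hardness and W[1]-hardness results cited above.

\subsection{Our Techniques}

Identify assignments with $G=\F_2^n$. For each subspace $K$ in a suitable collection, we create a \emph{table} with one variable for each coset of $K$. An assignment puts a single $1$ in each table. Linear equations require the tables to have consistent marginals. Consistency of this kind goes back to the super-assignments of Dinur, Kindler, Raz and Safra \cite{DKRS03}. We construct $2^{O(\log^4n)}$ tables, each with $O(2^b)$ entries, where $b$ is a free parameter. We prove that every consistent family with at most $2^{b-O(\log^2n)}$ nonzero entries per table consists of the marginals of a single sparse function on $G$.

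The basic step replaces one large table $G/K$ by many smaller tables $G/(K+F_j)$. The subspaces $F_j$ are kernels of a lossless condenser, so a typical $F_j$ merges few elements of any sparse set. This lets us match nonzero entries across the smaller tables and assemble them into a point of $G/K$. Hair and Sahai \cite{HS26} introduced such a matching argument, which starts from the largest support and follows unique matches. They apply it to labels of points, lines and planes, using the condenser analysis of Kalev and Ta-Shma \cite{KT22}. Our Claim~\ref{clm:point} is an argument of the same kind. By subtracting the point found and repeating, as in the decoding of expander codes \cite{SS96}, we make the reconstruction exact.

The new ingredient is a recursion that brings the size of the tables down almost to the sparsity they can handle. A table of dimension $b+r$ can only afford to lose a constant fraction of its \emph{slack} $r$, because the overlaps among the smaller tables must still have dimension at least $b$. We therefore repeat the step $O(\log n)$ times. The obstacle is that the constraints created in one round must survive all later rounds, including constraints between tables of very different sizes. We write each constraint as a chain of marginalizations that lose one dimension at a time. Neighbouring tables then have almost equal slack and can be shrunk by the same subspaces $F_j$. As the $F_j$ are linear, shrinking commutes with marginalization.

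The late rounds need linear condensers that remain lossless on sets filling nearly the whole table. We obtain these by iterating Trevisan's extractor. There are $2^{O(\log^3n)}$ subspaces in each round, which accounts for the exponent $4$.

\medskip\noindent
{\bf Organization of the paper.} Section~\ref{sec:prelim} lists the tools we use. Section~\ref{sec:sep} constructs the subspaces $F_j$, and Section~\ref{sec:glue} proves the reconstruction step and the step of the recursion. Theorem~\ref{thm:main} is proved in Section~\ref{sec:red}, and the remaining results in Section~\ref{sec:cons}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Measures and Projections}

Let $G=\F_2^n$, where $n$ is sufficiently large, and fix an abelian group $R$. A \emph{measure} on a quotient $G/K$ is any function $\mu:G/K\to R$. Its \emph{weight} $\wt(\mu)$ is the size of its support. For $K\subseteq K'$, the \emph{projection} of $\mu$ to $G/K'$ assigns to each coset of $K'$ the sum of $\mu$ over the cosets of $K$ that it contains. Projections are additive, compose in the obvious way, and do not increase weight.

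An element of a set $A\subseteq G/K$ is \emph{isolated modulo $K'$} if no other element of $A$ has the same image in $G/K'$. If an element of the support of $\mu$ is isolated modulo $K'$, then the projection takes the same nonzero value at its image.

\subsection{Pseudorandomness Tools}

Lists may contain repetitions, and a random member of a list is chosen uniformly. A list of vectors in $\F_2^a$ is \emph{$\beta$-biased} if every nonzero linear form $\ell$ satisfies $|\mathbb{E}\,(-1)^{\ell({\bf s})}|\le\beta$ for a random member ${\bf s}$.

\begin{theorem}[\cite{AGHP92}]\label{thm:bias}
A $\beta$-biased list in $\F_2^a$ of length $O((a/\beta)^2)$ can be constructed in time $\poly(a/\beta)$.
\end{theorem}

\begin{theorem}[Linear strong extractors \cite{Tre01,RRV02}]\label{thm:ext}
There is a constant $c_0$ such that the following holds for $0<\xi<1/2$, $c_0\log^2(n/\xi)\le\kappa\le n$ and $1\le h\le\kappa/3$. In time $2^{O(\log^2(n/\xi))}$ one can construct a list of linear maps $E:\F_2^n\to\F_2^h$ with this property. For every $A\subseteq\F_2^n$ with $|A|\ge2^\kappa$, the statistical distance from uniform of $E(x)$, for $x$ uniform in $A$, is at most $\xi$ on average over $E$.
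\end{theorem}

This is Trevisan's extractor with the weak designs of Raz, Reingold and Vadhan. For each seed it outputs selected coordinates of an encoding of $x$ under a linear code, so it is linear.

\begin{theorem}[\cite{Vio09}]\label{thm:viola}
Let ${\bf s}$ be the sum of $D$ independent random members of a $\beta$-biased list in $\F_2^a$, and let ${\bf u}$ be uniform in $\F_2^a$. Every polynomial $P$ of degree at most $D$ satisfies
\[
\bigl|\mathbb{E}\,(-1)^{P({\bf s})}-\mathbb{E}\,(-1)^{P({\bf u})}\bigr|\le16\,\beta^{1/2^{D-1}}.
\]
\end{theorem}

\section{Separating Lists of Subspaces}\label{sec:sep}

\begin{definition}
A list $(F_1,\dots,F_q)$ of $d$-dimensional subspaces of $G$ is \emph{$\lambda$-separating} if every nonempty $A\subseteq G$ with $|A|\le2^{n-d-\lambda}$ satisfies
\[
\Pr_{x\in A,\ j\in[q]}\bigl[(x+F_j)\cap A\ne\{x\}\bigr]\le 0.01 .
\]
\end{definition}

In other words, the quotient maps form a linear lossless condenser. We construct one by the standard method of repeatedly extracting the remaining entropy \cite{WZ99,RRV02}.

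\begin{lemma}\label{lem:sep}
There is an integer $\lambda_0=O(\log^2n)$ such that, for every $1\le d\le n$, a $\lambda_0$-separating list of $d$-dimensional subspaces can be constructed in time $2^{O(\log^3n)}$.
\end{lemma}

\begin{proof}
Choose an integer $\kappa_*=O(\log^2n)$, at least $16$, such that Theorem~\ref{thm:ext} applies with $\xi=1/n$ whenever $\kappa_*/2\le\kappa\le n$. Put
\[
u=3(\kappa_*+8),\qquad \lambda_0=\lceil6\log n\rceil+u,\qquad \kappa_0=n-d-\lambda_0 .
\]
If $\kappa_0<0$, any list will do. Otherwise, as long as $\kappa_i>\kappa_*$, set
\[
h_i=\lfloor\kappa_i/4\rfloor,\qquad \kappa_{i+1}=\kappa_i-h_i+1,
\]
and choose $E_i$ at random from the list of Theorem~\ref{thm:ext} with $\kappa=\kappa_i-h_i$ and $h=h_i$. Since $\kappa_{i+1}\le\frac78\kappa_i$, this stops after $t\le\lceil6\log n\rceil$ rounds, with $0\le\kappa_t\le\kappa_*$. Then choose $u$ linear forms at random from a $\frac12$-biased list. All choices are independent.

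The total number of output bits is $\kappa_0-\kappa_t+t+u\le n-d$. Let $F$ be a $d$-dimensional subspace of the common kernel. Our list contains one such $F$ for each sequence of choices, so its length is $2^{O(\log^3n)}$.

Let $|A|\le2^{\kappa_0}$, let $x\in A$ be uniform, and let $A_i$ be the set of elements of $A$ that agree with $x$ under $E_0,\dots,E_{i-1}$. Condition on these maps and on $A_i$, so that $x$ is uniform in $A_i$, and suppose $|A_i|\le2^{\kappa_i}$. We claim that $|A_{i+1}|\le2^{\kappa_{i+1}}$ except with probability $2/n$. This is immediate if $|A_i|<2^{\kappa_i-h_i}$. Otherwise Theorem~\ref{thm:ext} applies to $A_i$. In any distribution on $\F_2^{h_i}$, the outcomes of probability above $2^{1-h_i}$ have total mass at most twice the distance from uniform. Hence, except with probability $2/n$, we have $|A_{i+1}|\le2^{1-h_i}|A_i|\le2^{\kappa_{i+1}}$.

Thus $|A_t|\le2^{\kappa_*}$ except with probability $2t/n$. Each element of $A_t\setminus\{x\}$ agrees with $x$ on the last $u$ forms with probability at most $(3/4)^u\le2^{-\kappa_*-8}$. The total failure probability is at most $2t/n+2^{-8}\le0.01$.
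\end{proof}

The separating property passes to every quotient of $G$.

\begin{lemma}\label{lem:quot}
Let $(F_1,\dots,F_q)$ be a $\lambda$-separating list of $d$-dimensional subspaces. Let $\dim G/K=m$, let $A\subseteq G/K$ be nonempty, and let $j,l\in[q]$ be uniform and independent.
\begin{itemize}
\item[(a)] Suppose $|A|\le2^{m-d-\lambda}$ and let $a\in A$ be uniform. With probability at least $0.99$, we have $F_j\cap K=0$ and $a$ is isolated modulo $K+F_j$.
\item[(b)] Suppose $|A|\le2^{m-2d-\lambda}$. The expected number of elements of $A$ that are not isolated modulo $K+F_j+F_l$ is at most $0.04|A|$.
\end{itemize}
\end{lemma}

\begin{proof}
The preimage $\tilde A\subseteq G$ of $A$ has at most $2^{n-d-\lambda}$ elements. Let $x$ be uniform in the coset $a$, so that $x$ is uniform in $\tilde A$. If either conclusion of (a) fails, then $x+F_j$ contains a second point of $\tilde A$. This proves (a).

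For (b), define the \emph{loss} of a map on a set as the size of the set minus the size of its image. The number of non-isolated elements lies between the loss and twice the loss. By (a), passing to $G/(K+F_j)$ has expected loss at most $0.01|A|$. That quotient has dimension at least $m-d$, so (a) applies again to the image, and passing on to $G/(K+F_j+F_l)$ loses at most another $0.01|A|$ in expectation.
\end{proof}

We will use two consequences of part (a). First, taking $A=\{0\}$ gives
\begin{equation}\label{eq:direct}
\Pr_j[F_j\cap K=0]\ge0.99\qquad\text{whenever }\dim G/K\ge d+\lambda .
\end{equation}
Second, sparse measures are detected by their projections.

\begin{corollary}\label{cor:detect}
In the setting of Lemma~\ref{lem:quot}, let $\nu$ be a nonzero measure on $G/K$ of weight at most $2^{m-d-\lambda}$. Then there is a $j$ with $F_j\cap K=0$ such that the projection of $\nu$ to $G/(K+F_j)$ is nonzero.
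\end{corollary}

\section{Reconstructing Sparse Measures}\label{sec:glue}

Throughout this section, $\cF=(F_1,\dots,F_q)$ is a $\lambda$-separating list of $d$-dimensional subspaces, and $S$ is a positive integer.

\subsection{A Single Table}

\begin{lemma}[Gluing]\label{lem:glue}
Let $\dim G/K=m$ and $J=\{j:F_j\cap K=0\}$, and suppose $3S\le2^{m-3d-\lambda}$. For each $j\in J$, let $\mu_j$ be a measure on $G/(K+F_j)$ of weight at most $S$. Suppose that for all $j,l\in J$, the measures $\mu_j$ and $\mu_l$ have the same projection to $G/(K+F_j+F_l)$. Then there is a measure on $G/K$ of weight at most $2S$ that projects to $\mu_j$ for every $j\in J$.
\end{lemma}

Call a family $(\mu_j)_{j\in J}$ \emph{compatible} if it satisfies the condition on pairs. The main step is to find one point of the desired measure.

\begin{claim}\label{clm:point}
Let $(\mu_j)_{j\in J}$ be a compatible family of measures, not all zero, each of weight at most $3S$. Then there are $x\in G/K$ and a nonzero $\rho\in R$ such that $\mu_l(x+F_l)=\rho$ for at least $3/4$ of the indices $l\in J$.
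\end{claim}

\begin{proof}
Let $A_j$ be the support of $\mu_j$, and let $W=\max_j|A_j|\ge1$. Write $K_{ij}=K+F_i+F_j$ and $K_{ijl}=K_{ij}+F_l$. Random indices in this proof are uniform and independent in $J$. By \eqref{eq:direct}, $|J|\ge0.99q$.

Let $Z_i(j,l)$ be the number of elements of $A_i$ that are not isolated modulo $K_{ijl}$. Lemma~\ref{lem:quot}(b), applied to $K+F_i$, gives
\begin{equation}\label{eq:Z}
\mathop{\mathbb{E}}_{j,l}Z_i(j,l)\le\frac{0.04}{0.99^2}\,|A_i|\le0.05\,W\qquad\text{for every }i\in J.
\end{equation}
Suppose $a\in A_i$ is isolated modulo $K_{ijl}$. Then it is isolated modulo $K_{ij}$, so the common projection of $\mu_i$ and $\mu_j$ to $G/K_{ij}$ is nonzero at the image of $a$. Hence some element of $A_j$ has the same image in $G/K_{ij}$. We call it a \emph{partner} of $a$. Distinct isolated elements have distinct partners. Taking $i$ with $|A_i|=W$ and using \eqref{eq:Z}, we obtain
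\begin{equation}\label{eq:avg}
\mathop{\mathbb{E}}_j|A_j|\ge0.95\,W.
\end{equation}

Call $a\in A_i$ \emph{clean} for $(j,l)$ if its coset of $K_{ijl}$ contains exactly one element of each of $A_i$, $A_j$ and $A_l$. An element isolated modulo $K_{ijl}$ has partners in $A_j$ and $A_l$. It can therefore fail to be clean only if its coset contains a non-isolated element of $A_j$ or $A_l$. So at most
\[
Z_i(j,l)+Z_j(i,l)+Z_l(i,j)
\]
elements of $A_i$ are not clean. By \eqref{eq:Z}, the mean of this sum over $i,j,l$ is at most $0.15\,W$. Comparing with \eqref{eq:avg}, we can fix $i\in J$ and $a\in A_i$ with
\[
\Pr_{j,l}[\,a\text{ is not clean for }(j,l)\,]\le\frac{0.15}{0.95}<0.16 .
\]
Applying \eqref{eq:direct} to $K+F_i$ and to $K_{ij}$ shows that the sum $K+F_i+F_j+F_l$ fails to be direct with probability less than $0.03$. Hence we can fix $j\in J$ such that, for at least $3/4$ of the $l\in J$, the element $a$ is clean for $(j,l)$ and this sum is direct.

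Consider such an $l$. Let $a_j\in A_j$ and $a_l\in A_l$ be the unique elements in the coset of $K_{ijl}$ containing $a$. By uniqueness, $a_j$ and $a_l$ are the partners of $a$, and $a_l$ is the partner of $a_j$. In particular, $a_j$ is the only element of $A_j$ congruent to $a$ modulo $K_{ij}$, so it does not depend on $l$. The measures $\mu_i$ and $\mu_l$ have the same projection to $G/K_{ijl}$, so $\mu_l(a_l)=\mu_i(a)$. Call this nonzero value $\rho$.

View $a$, $a_j$ and $a_l$ as subsets of $G/K$. They are cosets of the images of $F_i$, $F_j$ and $F_l$, and they intersect pairwise because they are partners. By directness, each intersection is a single point:
\[
a\cap a_j=\{x\},\qquad a_j\cap a_l=\{x'\},\qquad a_l\cap a=\{x''\}.
\]
Modulo $K$, we have $x-x'\in F_j$, $x'-x''\in F_l$ and $x''-x\in F_i$. These differences sum to zero, so by directness each is zero. Thus $x\in a_l$, and $\mu_l(x+F_l)=\rho$. Neither $x$ nor $\rho$ depends on $l$.
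\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:glue}]
While the family is nonzero, take $x$ and $\rho$ from Claim~\ref{clm:point}, and subtract from each $\mu_l$ the projection of the measure that has value $\rho$ at $x$ and zero elsewhere. The family remains compatible. At least $3/4$ of the weights drop by one, and the others grow by at most one. So $\sum_l\wt(\mu_l)$, which is initially at most $S|J|$, drops by at least $|J|/2$.

During the first $2S$ steps every weight remains at most $3S$, so the claim continues to apply. Hence the family becomes zero within $2S$ steps. The sum of the subtracted point measures is the required measure.
\end{proof}

\subsection{Diagrams of Tables}

\begin{definition}
A \emph{diagram} is a finite directed graph with a subspace $K_v\subseteq G$ at each vertex $v$, such that every arc $v\to w$ satisfies
\[
K_v\subseteq K_w\qquad\text{and}\qquad\dim K_w\le\dim K_v+1 .
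\]
We write $m(v)=\dim G/K_v$. The \emph{height} of the diagram is $\max_vm(v)$, and its \emph{size} is its number of vertices and arcs.

A \emph{section} is a family of measures $\mu_v$ on $G/K_v$ such that $\mu_v$ projects to $\mu_w$ for every arc $v\to w$. It is \emph{$S$-sparse} if every $\mu_v$ has weight at most $S$. It is \emph{induced} by a measure $\mu$ on $G$ if every $\mu_v$ is the projection of $\mu$.
\end{definition}

Let $\Gamma$ be a diagram of height at most $m+d$. Call a vertex \emph{high} if $m(v)\ge m$ and \emph{low} if $m(v)\le m$. A vertex with $m(v)=m$ is both. Since $m(\cdot)$ changes by at most one along an arc, every arc joins two high vertices or two low vertices. For a high vertex $v$, put $J(v)=\{j:F_j\cap K_v=0\}$.

\medskip\noindent
{\bf Construction of the reduced diagram $\Gamma'$.} The \emph{reduction of $\Gamma$ by $\cF$ to height $m$} consists of the following.
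\begin{enumerate}
\item The low vertices of $\Gamma$ and the arcs between them.
\item For each high $v$ and $j\in J(v)$, a new vertex $v_j$ with subspace $K_v+F_j$.
\item For each high $v$ and each pair $\{j,l\}\subseteq J(v)$ of distinct indices, a new vertex with subspace $K_v+F_j+F_l$, and directed paths to it from $v_j$ and from $v_l$.
\item For each arc $v\to w$ between high vertices and each $j\in J(w)$, an arc $v_j\to w_j$. Note that $J(w)\subseteq J(v)$.
\item For each $v$ with $m(v)=m$ and each $j\in J(v)$, a directed path from $v$ to $v_j$.
\end{enumerate}
Each path has $d$ arcs and new interior vertices, and it adds the basis vectors of the missing subspace one at a time. Thus $\Gamma'$ is a diagram. Its height is at most $m$, since $m(v_j)=m(v)-d$. Its size is at most $5nq^2$ times the size of $\Gamma$.

\begin{lemma}[Lifting]\label{lem:lift}
Suppose $4S\le2^{m-3d-\lambda}$. For every $S$-sparse section $\mu'$ of $\Gamma'$ there is a $2S$-sparse section of $\Gamma$ such that any measure on $G$ inducing it also induces $\mu'$.
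\end{lemma}

\begin{proof}
Let $v$ be high. By item~3, the measures $\mu'_{v_j}$ for $j\in J(v)$ form a compatible family. Lemma~\ref{lem:glue} gives a measure $\mu_v$ on $G/K_v$, of weight at most $2S$, that projects to each of them.

If $m(v)=m$, then by item~5 the measure $\mu'_v$ has these same projections. The difference $\mu_v-\mu'_v$ has weight at most $3S$, so it is zero by Corollary~\ref{cor:detect}. We may therefore set $\mu_v=\mu'_v$ for all low $v$ without ambiguity. The constraints on arcs between low vertices hold by item~1.

Let $v\to w$ be an arc between high vertices, and let $\nu$ be the projection of $\mu_v$ to $G/K_w$, minus $\mu_w$. Fix $j\in J(w)$. The measure $\mu_v$ projects to $\mu'_{v_j}$, which projects to $\mu'_{w_j}$ by item~4. The measure $\mu_w$ also projects to $\mu'_{w_j}$. Hence $\nu$ projects to zero on $G/(K_w+F_j)$ for every $j\in J(w)$. As $\wt(\nu)\le4S$, Corollary~\ref{cor:detect} gives $\nu=0$. So $(\mu_v)$ is a $2S$-sparse section of $\Gamma$.

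Suppose a measure on $G$ induces this section. Then its projections agree with $\mu'$ at the low vertices and at the vertices $v_j$. Every other vertex of $\Gamma'$ is reached from one of these by a directed path, so they agree with $\mu'$ everywhere.
\end{proof}

\section{Hardness Reduction for \textsc{EvenSet}}\label{sec:red}

This section proves Theorem~\ref{thm:main}. We may assume that the formula has at least one clause and no repeated clauses, so that it has $O(n^3)$ clauses.

\subsection{The Tables}

For a clause $c$, let $U_c\subseteq G$ be the subspace of vectors that vanish on the variables of $c$. It has codimension at most $3$. If $K\subseteq U_c$, then the truth value of $c$ is constant on each coset of $K$.

Put $\lambda=\lambda_0+3$. For $1\le d\le n/4$, take the list of $(d+3)$-dimensional subspaces from Lemma~\ref{lem:sep}, and replace each member $F$ by a $d$-dimensional subspace of $F\cap U_c$. The resulting list $\cF_{d,c}$ is $\lambda$-separating. So is the concatenation $\cF_d$ of these lists over all clauses $c$. Let $q=2^{O(\log^3n)}$ bound the lengths of all the lists $\cF_d$, and set
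\[
Q=(5nq^2)^{\lceil6\log n\rceil}=2^{O(\log^4n)},\qquad b=\lfloor\log(N/Q)\rfloor-3 .
\]
We choose the constant $C$ so that $k\ge Q\cdot2^{\lambda+\lceil6\log n\rceil+6}$. Since $k\le N\le2^n$, we have $0<b<n$.

Let $\Gamma_0$ be a single vertex with subspace $0$, and let $m_0=n$. As long as $m_i-b\ge4$, set
\[
d_i=\lfloor(m_i-b)/4\rfloor,\qquad m_{i+1}=m_i-d_i,
\]
and let $\Gamma_{i+1}$ be the reduction of $\Gamma_i$ by $\cF_{d_i}$ to height $m_{i+1}$. These choices give
\begin{equation}\label{eq:slack}
m_{i+1}-3d_i\ge b\qquad\text{and}\qquad m_{i+1}-b\le\tfrac78(m_i-b).
\end{equation}
The process therefore stops after $T\le\lceil6\log n\rceil$ rounds. The final diagram $\Gamma_T$ has size at most $Q$ and height at most $b+3$. Define
\[
S=2^{b-\lambda-T-2}.
\]
Since $2^b>N/(16Q)$, we have $S>N/k\ge1$.

\subsection{Constraints}

There is one variable $\mu_v(y)$ for each vertex $v$ of $\Gamma_T$ and each coset $y\in G/K_v$. This gives at most $Q\cdot2^{b+3}\le N$ variables. We add dummy variables, each constrained to be zero, until there are exactly $N$. The other rows of ${\bf M}$ are as follows.

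\medskip\noindent
\emph{Consistency constraints}: for each arc $v\to w$ and each $y'\in G/K_w$,
\[
\sum_{y\in G/K_v:\ y\subseteq y'}\mu_v(y)-\mu_w(y')=0 .
\]

\noindent
\emph{Clause constraints}: $\mu_v(y)=0$ whenever some clause $c$ with $K_v\subseteq U_c$ is false on $y$.

\medskip
Let $I$ be the set of variables belonging to one fixed vertex of $\Gamma_T$. The whole construction takes time $\poly(N)$.

\subsection{YES Case}

Let $x\in G$ satisfy the formula. For each vertex $v$, set $\mu_v(x+K_v)=1$, and set all other variables to zero. Every constraint holds over $\Z$. The solution has weight at most $Q\le k$, and exactly one of its ones lies in $I$.

\subsection{NO Case}

Suppose the formula is unsatisfiable, and consider a solution over $R$ of weight at most $N/k$. It is an $S$-sparse section of $\Gamma_T$. We show that it is zero.

Apply Lemma~\ref{lem:lift} for $i=T-1,\dots,0$ in turn. The section of $\Gamma_{i+1}$ to be lifted is $2^{T-i-1}S$-sparse, and by \eqref{eq:slack},
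\[
4\cdot2^{T-i-1}S\le2^{b-\lambda}\le2^{m_{i+1}-3d_i-\lambda},
\]
so the lemma applies. A section of $\Gamma_0$ is just a measure on $G$. We conclude that our solution is induced by a measure $\mu$ on $G$ of weight at most $2^TS\le2^{b-\lambda}$.

Fix a clause $c$, and let $\nu$ be the restriction of $\mu$ to the assignments that falsify $c$. Let $v$ be a vertex of $\Gamma_T$ with $K_v\subseteq U_c$. The projection of $\nu$ to $G/K_v$ is the restriction of $\mu_v$ to the cosets on which $c$ is false. By the clause constraints, it is zero.

Suppose nevertheless that $\nu\ne0$. We show by induction that each $\Gamma_i$ has a vertex $v$ such that $K_v\subseteq U_c$ and $\nu$ has nonzero projection to $G/K_v$. This holds for $\Gamma_0$. Let $v$ be such a vertex of $\Gamma_i$. If $v$ is low, it is also a vertex of $\Gamma_{i+1}$. If $v$ is high, then $m(v)-d_i\ge b$ by \eqref{eq:slack}, so Corollary~\ref{cor:detect} applies to the projection of $\nu$ and the list $\cF_{d_i,c}$. It yields a member $F_j\subseteq U_c$ of $\cF_{d_i}$ with $j\in J(v)$, such that $\nu$ has nonzero projection to $G/(K_v+F_j)$. The vertex $v_j$ of $\Gamma_{i+1}$ is then as required. For $i=T$ this contradicts the previous paragraph.

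Hence $\mu$ vanishes on every assignment that falsifies a clause. As the formula is unsatisfiable, $\mu=0$, and the solution is zero. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Hardness for Codes, Learning and Lattices}\label{sec:cons}

Let $\delta\in(0,1)$ be as in Hypothesis~\ref{hyp}. Given a formula on $n$ variables, apply Theorem~\ref{thm:main} with $N=2^{\lceil n^{\delta/2}\rceil}$. Then $\log n=O(\log\log N)$, so every quantity of the form $2^{O(\log^4n)}$ is at most $k_c(N)$ for a suitable constant $c$. Each instance below is computed in time $\poly(N)$. A polynomial time algorithm for it would decide the formula in time $2^{O(n^{\delta/2})}$, contradicting the hypothesis. For the remark at the end of Section~1.1, assume $\gamma<1$ and take $\log N=\lceil(\log n)^{5/\gamma}\rceil$ instead.

Let ${\bf M}'$ be ${\bf M}$ with the indicator vector of $I$ appended as a last row, and let ${\bf t}=(0,\dots,0,1)$. In the YES case, ${\bf M}'{\bf x}={\bf t}$ has a $k$-sparse solution in $\{0,1\}^N$. In the NO case, every solution of this system is a nonzero solution of ${\bf Mx}={\bf 0}$, and so has weight greater than $N/k$.

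\subsection{Approximation Factors and Juntas}

\begin{proof}[Proof of Corollary~\ref{cor:approx}]
Read ${\bf Mx}={\bf 0}$ and ${\bf M}'{\bf x}={\bf t}$ over the given field. In both systems the optima in the two cases differ by a factor greater than $N/k^2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lattice}]
For the shortest vector problem, use the lattice $\{{\bf x}\in\Z^N:{\bf Mx}={\bf 0}\}$, a basis of which can be computed in polynomial time. In the YES case it contains a nonzero vector with $\|{\bf x}\|_p^p\le k$. In the NO case every nonzero vector has $\|{\bf x}\|_p^p>N/k$.

For the closest vector problem, use the integer kernel of ${\bf M}'$, and take as target any integer solution of ${\bf M}'{\bf x}={\bf t}$. The differences between the target and the lattice points are exactly the integer solutions of this system, so the same bounds apply. If the first lattice is zero, or if there is no target, the formula is unsatisfiable.
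\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:junta}]
Take the row space of $[{\bf M}'\mid{\bf t}]$ over $\F_2$. In the YES case, $y=\langle{\bf x},{\bf z}\rangle$ on this subspace, where ${\bf x}$ is the $k$-sparse solution.

In the NO case, suppose ${\bf M}'{\bf x}=s\,{\bf t}$ with $s\in\F_2$ and $\wt({\bf x})\le N/k$. Then ${\bf Mx}={\bf 0}$, so ${\bf x}={\bf 0}$ and $s=0$. Thus any set of at most $N/k$ columns of ${\bf M}'$, together with ${\bf t}$, is linearly independent. The corresponding coordinates of ${\bf z}$ and the label $y$ are therefore jointly uniform.
\end{proof}

\subsection{Balanced Codes and Noisy Parities}

We amplify the relative distance by the expander method of Alon et al.\ \cite{ABNNR92}.

\begin{lemma}\label{lem:amp}
Fix $\eps\in(0,1/2)$, and let $N$ be a power of two and $k\le N$. In time $\poly(N)$ one can construct an injective linear map $\Phi:\F_2^N\to\F_2^{N'}$, with $N\le N'\le N\cdot\poly(k\log N)$, such that:
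\begin{itemize}
\item[(a)] If $\wt({\bf x})\le k$, then $\wt(\Phi{\bf x})\le\poly(k\log N)$.
\item[(b)] If $\wt({\bf x})\ge N/k$, then $\wt(\Phi{\bf x})$ lies between $(1/2-\eps)N'$ and $(1/2+\eps)N'$.
\end{itemize}
\end{lemma}

\begin{proof}
Index the coordinates by $\F_2^{\log N}$. Using Theorem~\ref{thm:bias}, take a $\beta$-biased list $B$ in this space, with $\beta=\eps/k$, and an $\eps$-biased list $B'$ in $\F_2^{|B|}$. Both have length $\poly(k\log N)$. For a coordinate $u$, let ${\bf x}[u]=(x_{u+s})_{s\in B}$. Define
\[
(\Phi{\bf x})_{u,\xi}=\langle\xi,{\bf x}[u]\rangle\qquad\text{for all $u$ and all }\xi\in B'.
\]
If ${\bf x}[u]\ne{\bf 0}$, the fraction of $\xi$ giving the value $1$ is within $\eps/2$ of $1/2$. In particular, $\Phi$ is injective. If $\wt({\bf x})\le k$, at most $k|B|$ of the vectors ${\bf x}[u]$ are nonzero, which proves (a).

For (b), let $\theta=\wt({\bf x})/N\ge1/k$. The Cayley graph generated by $B$ has all nontrivial eigenvalues at most $\beta$ in absolute value. Hence, for uniform $u$, the fraction of ones in ${\bf x}[u]$ has mean $\theta$ and variance at most $\beta^2\theta$. By Chebyshev's inequality, ${\bf x}[u]={\bf 0}$ with probability at most $\beta^2/\theta\le\eps$. So the relative weight of $\Phi{\bf x}$ lies between $(1-\eps)^2/2\ge1/2-\eps$ and $1/2+\eps/2$.
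\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:even}]
We may assume $\eps<1/2$. Let $\mathcal{C}$ be the kernel of ${\bf M}$ over $\F_2$, and output the code $\Phi(\mathcal{C})$, of length $N'\ge N$. In the YES case it has a nonzero word of weight $\poly(k\log N)=2^{O(\log^4n)}$. In the NO case Lemma~\ref{lem:amp}(b) applies to every nonzero word of $\mathcal{C}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:noisy}]
The last step of this proof follows Khot's argument in \cite{BGGS16}. Choose $\eps'\in(0,1/2)$ with $16(2\eps')^{1/2^{D-1}}\le2\eps$, and take $\Phi$ from Lemma~\ref{lem:amp} for $\eps'$. Let $\mathcal{C}$ be as above, and let $\sigma({\bf x})=\sum_{i\in I}x_i$. If $\sigma$ vanishes on $\mathcal{C}$, the formula is unsatisfiable. Otherwise choose a basis ${\bf g}_0,\dots,{\bf g}_r$ of $\mathcal{C}$ with $\sigma({\bf g}_0)=1$ and $\sigma({\bf g}_i)=0$ for $i\ge1$. For each $u\in[N']$, form the pair
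\[
{\bf z}_u=\bigl((\Phi{\bf g}_1)_u,\dots,(\Phi{\bf g}_r)_u\bigr),\qquad y_u=(\Phi{\bf g}_0)_u .
\]
Output the $(N')^D$ sums of ordered $D$-tuples of these pairs. Since $r<N$, we can pad the points with zeros to have exactly $N$ coordinates, which affects neither case.

In the YES case, write the sparse solution as ${\bf x}={\bf g}_0+\sum_{i\ge1}a_i{\bf g}_i$. Then $y_u+\langle{\bf a},{\bf z}_u\rangle=(\Phi{\bf x})_u$. So the parity ${\bf a}$ fails on at most a $D\cdot\wt(\Phi{\bf x})/N'\le2^{O(\log^4n)}/N$ fraction of the output pairs.

In the NO case, the values of a nonzero linear form on the pairs $({\bf z}_u,y_u)$ are the coordinates of $\Phi{\bf x}$ for some nonzero ${\bf x}\in\mathcal{C}$. These pairs therefore form a $2\eps'$-biased list in $\F_2^{r+1}$. For any polynomial $P$ of degree at most $D$, the polynomial $y+P({\bf z})$ is unbiased under the uniform distribution. By Theorem~\ref{thm:viola}, its bias on the output pairs is at most $2\eps$. Hence $P$ satisfies at most a $1/2+\eps$ fraction of them.
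\end{proof}

\begin{thebibliography}{ABNNR92}

\bibitem[ABNNR92]{ABNNR92} N.~Alon, J.~Bruck, J.~Naor, M.~Naor and R.~M.~Roth. Construction of asymptotically good low-rate error-correcting codes through pseudo-random graphs. \emph{IEEE Trans.\ Inform.\ Theory}, 1992.

\bibitem[ABSS97]{ABSS97} S.~Arora, L.~Babai, J.~Stern and Z.~Sweedyk. The hardness of approximate optima in lattices, codes, and systems of linear equations. \emph{J.\ Comput.\ Syst.\ Sci.}, 1997.

\bibitem[AGHP92]{AGHP92} N.~Alon, O.~Goldreich, J.~H\aa stad and R.~Peralta. Simple constructions of almost $k$-wise independent random variables. \emph{Random Structures \& Algorithms}, 1992.

\bibitem[AK14]{AK14} P.~Austrin and S.~Khot. A simple deterministic reduction for the gap minimum distance of code problem. \emph{IEEE Trans.\ Inform.\ Theory}, 2014.

\bibitem[APY09]{APY09} N.~Alon, R.~Panigrahy and S.~Yekhanin. Deterministic approximation algorithms for the nearest codeword problem. \emph{APPROX-RANDOM}, 2009.

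\bibitem[BBE+21]{BBE21} A.~Bhattacharyya, \'E.~Bonnet, L.~Egri, S.~Ghoshal, Karthik C.~S., B.~Lin, P.~Manurangsi and D.~Marx. Parameterized intractability of Even Set and Shortest Vector Problem. \emph{J.\ ACM}, 2021.

\bibitem[BCGR23]{BCGR23} H.~Bennett, M.~Cheraghchi, V.~Guruswami and J.~Ribeiro. Parameterized inapproximability of the minimum distance problem over all fields and the shortest vector problem in all $\ell_p$ norms. \emph{STOC}, 2023.

\bibitem[BGGS16]{BGGS16} A.~Bhattacharyya, A.~Gadekar, S.~Ghoshal and R.~Saket. On the hardness of learning sparse parities. \emph{ESA}, 2016. arXiv:1511.08270.

\bibitem[BK02]{BK02} P.~Berman and M.~Karpinski. Approximating minimum unsatisfiability of linear equations. \emph{SODA}, 2002.

\bibitem[CW12]{CW12} Q.~Cheng and D.~Wan. A deterministic reduction for the gap minimum distance problem. \emph{IEEE Trans.\ Inform.\ Theory}, 2012.

\bibitem[DKRS03]{DKRS03} I.~Dinur, G.~Kindler, R.~Raz and S.~Safra. Approximating CVP to within almost-polynomial factors is NP-hard. \emph{Combinatorica}, 2003.

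\bibitem[DMS03]{DMS03} I.~Dumer, D.~Micciancio and M.~Sudan. Hardness of approximating the minimum distance of a linear code. \emph{IEEE Trans.\ Inform.\ Theory}, 2003.

\bibitem[GG00]{GG00} O.~Goldreich and S.~Goldwasser. On the limits of nonapproximability of lattice problems. \emph{J.\ Comput.\ Syst.\ Sci.}, 2000.

\bibitem[GR26]{GR26} V.~Guruswami and X.~Ren. Deterministic parameterized inapproximability of nearest codeword and minimum distance. \emph{ECCC}, 2026.

\bibitem[H\aa s01]{Has01} J.~H\aa stad. Some optimal inapproximability results. \emph{J.\ ACM}, 2001.

\bibitem[HLLO26]{HLLO26} S.~Hirahara, B.~Lin, Y.~Liu and K.~Ogitsuka. Deterministic parameterized inapproximability of the shortest vector and minimum distance problems. arXiv:2611.26273, 2026.

\bibitem[HS26]{HS26} I.~M.~Hair and A.~Sahai. Resolving the hardness of approximation factor for the Euclidean shortest vector problem and more. arXiv:2612.12869, 2026.

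\bibitem[KT22]{KT22} I.~Kalev and A.~Ta-Shma. Unbalanced expanders from multiplicity codes. \emph{APPROX-RANDOM}, 2022.

\bibitem[Ope26]{Ope26} OpenAI. The Exponential Time Hypothesis is false. Preprint, October 2026.

\bibitem[Pra62]{Pra62} E.~Prange. The use of information sets in decoding cyclic codes. \emph{IRE Trans.\ Inform.\ Theory}, 1962.

\bibitem[RRV02]{RRV02} R.~Raz, O.~Reingold and S.~Vadhan. Extracting all the randomness and reducing the error in Trevisan's extractors. \emph{J.\ Comput.\ Syst.\ Sci.}, 2002.

\bibitem[SS96]{SS96} M.~Sipser and D.~A.~Spielman. Expander codes. \emph{IEEE Trans.\ Inform.\ Theory}, 1996.

\bibitem[Tre01]{Tre01} L.~Trevisan. Extractors and pseudorandom generators. \emph{J.\ ACM}, 2001.

\bibitem[Var97]{Var97} A.~Vardy. The intractability of computing the minimum distance of a code. \emph{IEEE Trans.\ Inform.\ Theory}, 1997.

\bibitem[Vio09]{Vio09} E.~Viola. The sum of $d$ small-bias generators fools polynomials of degree $d$. \emph{Computational Complexity}, 2009.

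\bibitem[WZ99]{WZ99} A.~Wigderson and D.~Zuckerman. Expanders that beat the eigenvalue bound: explicit construction and applications. \emph{Combinatorica}, 1999.

\end{thebibliography}
\end{document}
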